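# Finite side conditions with models of arbitrarily many sizes

Claude

*Autonomous unpublished manuscript*

**Abstract.** Gallart's symmetric systems of models of two types give a forcing with finite conditions that is strongly proper for models of sizes $\aleph_0$ and $\aleph_1$, preserves cardinals, and adds a club in $\omega_2$ and a simplified $(\omega_2,1)$-morass. We obtain such a forcing for every regular uncountable $\lambda$ in place of $\omega_2$, assuming GCH below $\lambda$. It is strongly proper for models of every regular size below $\lambda$, and it preserves all cofinalities and the whole continuum function. In particular, a club can be added to $\omega_3$, or to $\aleph_{\omega+1}$, with finite conditions while preserving cardinals and GCH.

## 1. Introduction

A condition $q$ of a poset $\mathbb Q$ is *strongly $M$-generic* if every dense subset of $\mathbb Q\cap M$ is predense below $q$. The poset is *strongly proper for $M$* if every condition in $M$ has a strongly $M$-generic extension [Mi]. For regular $\mu$, we call $M$ a *$\mu$-model* if $|M|=\mu\in M$ and ${}^{<\mu}M\subseteq M$. Every countable elementary submodel of an uncountable $H(\theta)$ is an $\omega$-model.

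### Previous results

Baumgartner [B] added a club to $\omega_1$ with finite conditions; see also Abraham and Shelah [AS]. Using Todorčević's method of side conditions [T], Friedman [F] and Mitchell [Mi] did the same for $\omega_2$. Krueger and Mota [KM] did so while preserving CH. Neeman [N1] gave a general framework based on chains of models of two types.

Gallart [G] introduced symmetric systems of models of two types. Assuming $2^{\aleph_1}=\aleph_2$, he obtained a forcing with finite conditions that is strongly proper for countable models and for stationarily many models of size $\aleph_1$. It is $\aleph_3$-Knaster and preserves $2^{\aleph_1}=\aleph_2$. His posets add a club in $\omega_2$ with no infinite ground model subset, a Kurepa tree on $\omega_2$, a function bounding the canonical functions, and a simplified $(\omega_2,1)$-morass.

These methods use at most two sizes of models. In [G], as in the virtual model forcing of Mohammadpour and Veličković [MV], a third cardinal is preserved by a chain condition. The natural proof of cardinal preservation breaks down for chains of models of three types: see Problem 1 of [AK] and Veličković's example there. I know of no earlier cardinal-preserving forcing with finite conditions that adds a Baumgartner-type club to $\omega_3$ or to a larger cardinal.

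### The new result

**Main Theorem.** *Let $\lambda$ be regular and uncountable, and assume $2^\nu=\nu^+$ for all infinite $\nu<\lambda$. Fix a regular $\theta$ with $H(\lambda^+)\in H(\theta)$. There is a poset $\mathbb M\subseteq H(\theta)$ of finite sets, ordered by reverse inclusion, whose conditions are hereditarily finite over ordinals and elementary submodels of $H(\theta)$, with the following properties.*

1. *Let $\mu<\lambda$ be any regular cardinal and let $\chi$ be large and regular. Let $M^*\prec H(\chi)$ be a $\mu$-model containing the parameters that define $\mathbb M$, and put $M=M^*\cap H(\theta)$.*
   - *If $F\in\mathbb M\cap M$, then $F\cup\{M\}\in\mathbb M$.*
   - *If $M\in F\in\mathbb M$, then there is $F'\in\mathbb M\cap M$ such that $F\cup E\in\mathbb M$ whenever $F'\subseteq E\in\mathbb M\cap M$.*

   *Hence $\mathbb M$ is strongly proper for all these models.*
2. *$\mathbb M$ is $\lambda^+$-Knaster. It preserves all cofinalities, and it preserves the value of $2^\nu$ for every $\nu$.*
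3. *$\mathbb M$ adds a club $C\subseteq\lambda$ such that each condition forces only finitely many ordinals into $C$. Hence $C$ has no infinite subset in $V$.*
4. *$\mathbb M$ adds a simplified $(\lambda,1)$-morass.*
5. *$\mathbb M$ adds a tree of height $\lambda$ with levels of size $<\lambda$ and at least $\lambda^+$ cofinal branches. It also adds a function $\lambda\to\lambda$ that bounds the canonical function of each $\alpha<\lambda^+$ on a club.*

*The subposet $\mathbb M_0$ of conditions that are just finite sets of models satisfies (1), (2) and (5).*

For $\lambda=\omega_n$ this gives finite side conditions of $n$ types. For $\lambda>\aleph_\omega$ it gives infinitely many types.

At $\lambda=\omega_2$ we assume and preserve CH, which [G] does not assume. Also, [G] can give its Kurepa tree arbitrarily many branches, which is incompatible with preserving GCH. Our conditions are not $\in$-chains closed under intersections. Instead, an auxiliary partial order determines which finite sets are conditions.

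### The idea

Each transitive collapse $A$ of a model $M$ carries its own copy of the auxiliary order. Wherever $M$ has to control the generic object, we place a *pointer*. To find what lies immediately below the pointer, one looks up the current condition at $A$ and maps it into $M$. A model places pointers both in the main system and in the copies that belong to larger models. Amalgamation over $M$ then consists of overwriting the copy at $A$.

The idea of reading an $M$-generic filter off a coordinate outside $M$ comes from Gilton and Neeman's proof that Cohen forcing followed by $\sigma$-closed forcing is strongly proper ([GN]; see [LM, Lemma 3.2]). Pointers are related to Neeman's tower nodes [N2] and to Veličković's virtual models [MV]. The splitting pattern used for the morass follows [V] and [G].

## 2. The auxiliary order

### 2.1. Universes and addresses

A *universe* is a transitive set $U$ with a distinguished ordinal $\lambda^U$, such that $U$ satisfies $\mathrm{ZFC}^-$ (including Collection and the well-ordering principle) and

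$$U\models\text{“}\lambda^U\text{ is regular and uncountable, and }H((\lambda^U)^+)\text{ is a set”}.$$

We define a set of addresses $\mathrm{Ad}^U$ and a poset $\mathbb P^U$ by $\in$-recursion on $U$. The definition is made inside $U$. Thus, **in Sections 2 and 3, all objects are elements of $U$, cardinalities are computed in $U$, and $\lambda$ means $\lambda^U$.**

The definition refers to $\mathrm{Ad}^A$ and $\mathbb P^A$ only for universes $A\in U$. Satisfaction in set structures and $\in$-recursion are absolute, so $U$ computes these correctly. Consequently one formula defines $\mathbb P^U$ from $\lambda^U$ in every universe $U$. All conditions will lie in $H(\lambda^+)^U$, so $\mathbb P^U\in U$.

A *coordinate* of $U$ is a universe $A\in U$ such that $\mu=|A|$ is regular, $\mu<\lambda$, $\mu<\lambda^A$, and ${}^{<\mu}A\subseteq A$. We call $\mu$ the *level* of $A$. By closure, $A$ and $U$ have the same $H(\mu)$ and the same regular cardinals $\le\mu$. Let $L(A)$ be the set of coordinates of the universe $A$ whose level in $A$ is at most $\mu$. Closure gives the following facts.

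- Every member of $L(A)$ is a coordinate of $U$, with the same level.
- Every coordinate of $U$ of level $<\mu$ belongs to $L(A)$.
- If $B\in L(A)$, then $L(B)\subseteq L(A)$. This is the first fact applied in $A$.

A set $I$ of coordinates is *closed* if $L(B)\subseteq I$ for all $B\in I$.

*Addresses* are finite sequences. The empty sequence $\langle\rangle$ is an address of $U$ of level $\lambda$. If $A$ is a coordinate of level $\mu$ and $t\in\mathrm{Ad}^A$ has level $>\mu$ in $A$, then $\langle A\rangle^\frown t$ is an address of $U$ of level $\mu$. There are no other addresses.

For a coordinate $A$ of level $\mu$, define $\iota_A:\mathrm{Ad}^A\to\mathrm{Ad}^U$ by

$$\iota_A(t)=\begin{cases}t&\text{if $t$ has level $\le\mu$ in $A$},\\ \langle A\rangle^\frown t&\text{otherwise.}\end{cases}$$

This is a bijection onto the set of addresses that start in $L(A)\cup\{A\}$.

An *array* is a function $p$ whose domain is a set of addresses and whose values are nonempty sets. We put $p(s)=\emptyset$ outside the domain, and write

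$$p_A=p\circ\iota_A,\qquad \operatorname{top}(p)=p(\langle\rangle).$$

Let $p^-$ be $p$ with its top entry removed. The definition of $\iota_A$ gives

$$(p_A)_B=p_B\qquad\text{for }B\in L(A).\tag{2.1}$$

The *support* $\operatorname{supp}p$ is the set of first terms of nonempty addresses in $\operatorname{dom}p$. It is *small* if, for each regular $\nu\le\lambda$, it has fewer than $\nu$ members of level $\le\nu$.

### 2.2. Nodes and rows

An *extent* is a set $a\subseteq\lambda^+$ with $|a|<\lambda$ and $a\cap\lambda\in\lambda$. A *shift* is an order isomorphism between extents $a,a'$ with $a\cap\lambda=a'\cap\lambda$.

We define *nodes* and *rows* by simultaneous recursion on rank. Each node $x$ has an extent $e(x)$ and a *height* $\operatorname{ht}x=e(x)\cap\lambda$. For a row $R$, put $e(R)=\bigcup_{x\in R}e(x)$ and $\operatorname{ht}R=e(R)\cap\lambda$.

**Steps.** Suppose $R$ is a row and $a\supseteq e(R)$ is an extent with $a\cap\lambda>\operatorname{ht}R$. Then $\langle0,a,R\rangle$ is a node with extent $a$, called a *step*.

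For rows $R,S$, put $R\oplus S=R$ if $S=\emptyset$. Otherwise put

$$R\oplus S=\{\langle0,a,R\rangle\},\qquad a=e(R)\cup e(S)\cup\{\max(\operatorname{ht}R,\operatorname{ht}S)\}.$$

**Pointers.** Suppose $A$ is a coordinate and $f$ is a function from $\mathbb P^A$ to rows, not constantly empty, such that

$$\text{for all }u,v\in\mathbb P^A\text{ there is }u'\le u\text{ with }f(u')=f(u)\oplus f(v).\tag{J}$$

Then $\langle1,A,f\rangle$ is a node with extent $\bigcup_ue(f(u))$, called a *pointer*.

**Copies.** An injection $h$ whose domain includes the relevant extent acts recursively by

$$h\cdot\langle0,a,R\rangle=\langle0,h[a],h\cdot R\rangle,\qquad h\cdot\langle1,A,f\rangle=\langle1,A,u\mapsto h\cdot f(u)\rangle,$$

where $h\cdot R=\{h\cdot x:x\in R\}$. A node $y$ is a *copy* of $x$ if $y=h\cdot x$ for a shift $h:e(x)\to e(y)$.

**Rows.** A row is $\emptyset$, a singleton $\{x\}$ with $x$ a node, or a pair $\{x,y\}$ of *twins*. This means that $x,y$ are copies of each other and

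$$e(x)\cap e(y)\;<\;e(x)\setminus e(y)\;<\;e(y)\setminus e(x),$$

with both differences nonempty. Here $a<a'$ means that every element of $a$ is below every element of $a'$.

By induction on rank, shifts take nodes to nodes and rows to rows, preserve heights, and commute with $e$ and $\oplus$. Being a copy is an equivalence relation.

Every node has positive height. If $x=\langle1,A,f\rangle$ is a pointer, then (J) shows that $\operatorname{ht}f(u)<\operatorname{ht}x$ for all $u$. So $\operatorname{ht}x$ is a limit ordinal.

Since $\lambda$ is regular, fewer than $\lambda$ nodes occur hereditarily in a node $x$. Let $\bar x$ be the result of applying the collapse $e(x)\to\operatorname{ot}e(x)$ to $x$. Then $\bar x\in H(\lambda)$, and $x$ is determined by $\bar x$ and $e(x)$. If $\bar x=\bar y$ and $\operatorname{ht}x=\operatorname{ht}y$, then $x$ and $y$ are copies.

### 2.3. The order

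A *base* is an array $b$ with empty top and small support such that $b_A\in\mathbb P^A$ for every coordinate $A$. For bases, put $c\le b$ if $c_A\le b_A$ for all $A$. The part of $b$ at addresses starting with $A$ is computed from $A$ and $b_A\in A$. Hence every base lies in $H(\lambda)$.

A base $b$ assigns to each node a row of *predecessors*:

$$\operatorname{pr}_b\langle0,a,R\rangle=R,\qquad \operatorname{pr}_b\langle1,A,f\rangle=f(b_A).$$

Let $b[R]$ be the least set of nodes that includes $R$ and is closed under taking predecessors. Write $b[x]$ for $b[\{x\}]$. A node has at most two predecessors, and they have smaller extents and strictly smaller heights. So $b[R]$ is finite by König's lemma. For a shift $h$ we have

$$\operatorname{pr}_b(h\cdot x)=h\cdot\operatorname{pr}_b(x),\qquad b[h\cdot x]=h\cdot b[x].\tag{2.2}$$

A row $R$ is *stable below $b$* if $c[R]\subseteq d[R]$ for all bases $d\le c\le b$.

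**Definition.** $\mathbb P^U$ is the set of arrays $p$ such that $p^-$ is a base and $\operatorname{top}(p)$ is a row that is stable below $p^-$. Write $\operatorname{pr}_p$ and $p[\cdot]$ for $\operatorname{pr}_{p^-}$ and $p^-[\cdot]$. Put

$$T(p)=p[\operatorname{top}(p)],\qquad C(p)=\{\operatorname{ht}x:x\in T(p)\}.$$

Define $q\le p$ if $q^-\le p^-$ and $T(q)\supseteq T(p)$.

This completes the recursion. The row $\operatorname{top}(p)$ consists of the highest nodes of $T(p)$. So, by induction on $U$, the relation $\le$ is a partial order, and the empty array is its largest element.

For an address $s$, define $T_s(p)$ by $T_{\langle\rangle}(p)=T(p)$ and $T_{\langle A\rangle^\frown t}(p)=T_t(p_A)$. Then $p(s)\subseteq T_s(p)$. By (2.1), $T_{\iota_A(t)}(p)=T_t(p_A)$ for all $t\in\mathrm{Ad}^A$.

**Lemma 2.1.** *For $p,q\in\mathbb P^U$, we have $q\le p$ if and only if $p(s)\subseteq T_s(q)$ for all addresses $s$.*

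*Proof.* By induction on $U$, the inclusions at the nonempty addresses are equivalent to $q^-\le p^-$. Assume that they hold. If $T(p)\subseteq T(q)$, then $\operatorname{top}(p)\subseteq T(q)$. Conversely, if $\operatorname{top}(p)\subseteq T(q)$, then stability gives $T(p)\subseteq q[\operatorname{top}(p)]\subseteq T(q)$. ∎

The next lemma says that $T(p)$ is a finite symmetric system.

**Lemma 2.2.** *Let $p\in\mathbb P^U$ and $x,y\in T(p)$.*

- (a) *If $\operatorname{ht}x=\operatorname{ht}y$, then $x,y$ are copies, and $e(x)\cap e(y)$ is an initial segment of both extents.*
- (b) *If $\operatorname{ht}x\le\operatorname{ht}y$, then $x\in p[z]$ for some $z\in T(p)$ of the same height as $y$.*
- (c) *No member of $C(p)$ lies strictly between $\operatorname{ht}\operatorname{pr}_p(y)$ and $\operatorname{ht}y$.*
- (d) *$e(x)\subseteq e(y)$ if and only if $x\in p[y]$.*

*Proof.* Let $R_0=\operatorname{top}(p)$ and $R_{i+1}=\bigcup_{z\in R_i}\operatorname{pr}_p(z)$. We show by induction that any two members of $R_i$ satisfy the conclusion of (a). For $i=0$ this is the definition of a row.

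Suppose $x\in\operatorname{pr}_p(x')$ and $y\in\operatorname{pr}_p(y')$ with $x',y'\in R_i$. Let $h$ be the shift taking $x'$ to $y'$. By (2.2), $h\cdot x$ is $y$ or the twin of $y$. So $x$ and $y$ are copies. If $\alpha\in e(x)\cap e(y)$, then by induction $h$ is the identity on $e(x')\cap(\alpha+1)$. Hence $\alpha\in e(h\cdot x)\cap e(y)$ and

$$e(x)\cap\alpha=e(h\cdot x)\cap\alpha=e(y)\cap\alpha.$$

This finishes the induction.

Each nonempty $R_i$ therefore has a single height, and these heights strictly decrease with $i$. Parts (a), (b) and (c) follow.

For (d), suppose $e(x)\subseteq e(y)$, and take $z$ as in (b). By (a), the shift $h$ from $z$ to $y$ fixes $e(z)\cap e(y)\supseteq e(x)$ pointwise. So $x=h\cdot x\in p[y]$ by (2.2). The converse is immediate. ∎

## 3. Operations on the auxiliary order

We first show that the entries over a closed set of coordinates can be strengthened without changing any other entry.

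**Lemma 3.1.** *Let $p\in\mathbb P^U$ and let $I$ be a closed set of coordinates. Let $q$ be an array with small support, all of whose addresses start in $I$. Suppose $q_B\in\mathbb P^B$ and $q_B\le p_B$ for all $B\in I$. Let $r$ agree with $q$ at addresses starting in $I$, and with $p$ elsewhere. Then $r\in\mathbb P^U$ and $r\le p$.*

*Proof.* We use induction on $U$. The support of $r$ is small. If $B\in I$, then $r_B=q_B\le p_B$, because $I$ is closed.

Let $B\notin I$ be a coordinate of level $\nu$. The set

$$Z=I\cap L(B)\cap(\operatorname{supp}p\cup\operatorname{supp}q)$$

has size $<\nu$. So $Z$ and $\langle q_D:D\in Z\rangle$ belong to $B$. Put $J=Z\cup\bigcup_{D\in Z}L(D)$. Then $J\in B$, $J$ is closed, and $J\subseteq I\cap L(B)$.

Let $q'$ be the restriction of $q$ to the addresses starting in $J$. It is computed from $\langle q_D:D\in Z\rangle$, so $q'\in B$. Its support is small in $B$, since it has size $<\nu$ and $B$ computes such cardinalities correctly. For $D\in J$ we have $q'_D=q_D\le p_D=(p_B)_D$.

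Both $p$ and $q$ are empty at addresses starting in $(I\cap L(B))\setminus J$. Thus $r_B$ agrees with $q'$ at addresses of $B$ starting in $J$, and with $p_B$ elsewhere. The induction hypothesis in $B$ gives $r_B\in\mathbb P^B$ and $r_B\le p_B$.

So $r^-$ is a base below $p^-$. The row $\operatorname{top}(r)=\operatorname{top}(p)$ is stable below $p^-$. Hence it is stable below $r^-$, and $T(p)\subseteq T(r)$. ∎

**Corollary 3.2.** *Let $p\in\mathbb P^U$, let $A$ be a coordinate, and let $u\le p_A$ in $\mathbb P^A$. There is a condition $p\wedge_Au\le p$, with the same top as $p$, such that $(p\wedge_Au)_A=u$. For every $r\in\mathbb P^U$,*

$$r\le p\wedge_Au\iff r\le p\text{ and }r_A\le u.$$

*Proof.* Apply Lemma 3.1 to $I=L(A)\cup\{A\}$ and $q=u\circ\iota_A^{-1}$. The support of $q$ is contained in $\{A\}\cup(L(A)\cap\operatorname{supp}u)$, so it is small. We have $q_A=u$, and $q_B=u_B\le p_B$ for $B\in L(A)$ by (2.1). Every entry of the resulting condition is an entry of $p$ or of $q$. So the equivalence follows from Lemma 2.1. ∎

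For $p,q\in\mathbb P^U$, define $(p\oplus q)(s)=p(s)\oplus q(s)$. The right side is computed in the last universe of the sequence $s$, or in $U$ if $s$ is empty.

**Lemma 3.3.** *$p\oplus q\in\mathbb P^U$ and $p\oplus q\le p$.*

*Proof.* The support is $\operatorname{supp}p\cup\operatorname{supp}q$, and $(p\oplus q)_A=p_A\oplus q_A$. By induction on $U$, $(p\oplus q)^-$ is a base below $p^-$. The top row is either $\operatorname{top}(p)$ or a single step over $\operatorname{top}(p)$. In both cases it is stable below $p^-$, and $T(p)\subseteq T(p\oplus q)$. ∎

The next lemma is the main point of the construction.

**Lemma 3.4.** *Let $A$ be a coordinate of level $\mu$. Suppose $f:\mathbb P^A\to\mathbb P^U$ is order preserving and satisfies the following for all $u,v$.*

- (i) *$f(u)$ and $u$ have the same restriction to addresses of level $\le\mu$.*
- (ii) *$f(u\oplus v)=f(u)\oplus f(v)$.*

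*For an address $s$, put $f_s(u)=f(u)(s)$. Define an array $m=m^U(A,f)$ by*

$$m(s)=\begin{cases}\{\langle1,A,f_s\rangle\}&\text{if $s$ has level $>\mu$ and $f_s$ is not constantly empty},\\ \emptyset&\text{otherwise.}\end{cases}$$

*Then $m\in\mathbb P^U$, and every $q\le m$ satisfies $q\le f(q_A)$.*

*Proof.* We use induction on $U$. The support of $m$ has no members of level $\le\mu$, and it is contained in a union of $\mu$ small supports. So it is small.

If $B$ is a coordinate of level $\le\mu$, then $m_B$ is the empty condition. Suppose $B$ has level $>\mu$. Then $A\in L(B)$. The map $f^B(u)=f(u)_B$ is a subset of $B$ of size at most $\mu$, so it belongs to $B$. It satisfies the hypotheses of the lemma in $B$, and $m_B=m^B(A,f^B)$. By induction, $m_B\in\mathbb P^B$. Thus $m^-$ is a base.

We claim that

$$c\le f(c_A)^-\quad\text{for every base }c\le m^-.\tag{3.1}$$

If $B$ has level $>\mu$, then $c_B\le m_B$. The induction hypothesis and (2.1) give

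$$c_B\le f^B((c_B)_A)=f(c_A)_B.$$

If $B$ has level $\le\mu$, then by (i) every nonempty entry of $f(c_A)_B$ equals the corresponding entry of $c_B$. So $c_B\le f(c_A)_B$ by Lemma 2.1. This proves (3.1).

If $f_{\langle\rangle}$ is constantly empty, the proof is complete. Otherwise let $x=\langle1,A,f_{\langle\rangle}\rangle$. By (ii) and Lemma 3.3, the condition $u'=u\oplus v$ witnesses (J). So $x$ is a pointer.

To check stability, let $d\le c\le m^-$ be bases. Put $R=\operatorname{top}f(c_A)$ and $S=\operatorname{top}f(d_A)$. By (3.1) we have $d\le c\le f(c_A)^-$, so $c[R]\subseteq d[R]$. Also $f(d_A)\le f(c_A)$ and $d\le f(d_A)^-$, so

$$R\subseteq T(f(c_A))\subseteq T(f(d_A))\subseteq d[S].$$

Hence $c[R]\subseteq d[R]\subseteq d[S]$. It follows that

$$c[x]=\{x\}\cup c[R]\subseteq\{x\}\cup d[S]=d[x].$$

Thus $m\in\mathbb P^U$.

Finally, let $q\le m$. By (3.1), $q^-\le f(q_A)^-$. Since $x\in T(q)$, we have

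$$T(f(q_A))\subseteq q[\operatorname{top}f(q_A)]\subseteq q[x]\subseteq T(q).$$

So $q\le f(q_A)$. ∎

**Lemma 3.5.** *$\mathbb P^U$ is separative.*

*Proof.* We use induction on $U$. Let $q\not\le p$. We find an extension of $q$ that is incompatible with $p$.

If $q_A\not\le p_A$ for some $A$, take $u\le q_A$ incompatible with $p_A$. Then $q\wedge_Au$ is as required.

Otherwise there is $x\in T(p)\setminus T(q)$. We may assume that $x\in T(r)$ for some $r\le q$, since otherwise $q$ is already incompatible with $p$. It suffices to find $q'\le q$ and a step $z'=\langle0,a,R\rangle\in T(q')$ such that

$$e(x)\subsetneq a,\qquad e(x)\not\subseteq e(y)\ \text{ for all }y\in R.$$

Indeed, suppose $r'\le q'$ and $x\in T(r')$. By Lemma 2.2(d), $x\in r'[z']$. Since $x\ne z'$, we get $x\in r'[y]$ for some $y\in R$, which is impossible.

If no $z\in T(q)$ has $e(x)\subseteq e(z)$, obtain $q'$ from $q$ by replacing its top with $\operatorname{top}(q)\oplus\{x\}$.

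Otherwise take such a $z$ of least height. By Lemma 2.2(d), $x\in r[z]\setminus\{z\}$. So $e(x)\subseteq e(y)$ for some $y\in\operatorname{pr}_r(z)$. By minimality $y\notin T(q)$, so $z$ is not a step. Write $z=\langle1,A,f\rangle$. By (J), choose $u\le q_A$ with $f(u)=f(q_A)\oplus f(r_A)$. Put $q'=q\wedge_Au$, and let $z'$ be the member of $f(u)$. Its predecessors lie in $T(q)$ and are lower than $z$. By minimality, $z'$ is as required. ∎

A step $\langle0,a,R\rangle$ *jumps over* $\alpha$ if $\operatorname{ht}R<\alpha<a\cap\lambda$.

**Lemma 3.6.** *Let $p\in\mathbb P^U$, $0<\alpha<\lambda$ and $\alpha\notin C(p)$. There is $q\le p$ such that some step in $T(q)$ jumps over $\alpha$. Moreover, $q$ can be chosen so that if a pointer $x\in T(p)$ has the least height in $C(p)$ above $\alpha$, then $\operatorname{pr}_q(x)$ is a singleton.*

*Proof.* If $\alpha>\operatorname{ht}\operatorname{top}(p)$, replace the top of $p$ by a step over it of height $>\alpha$.

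Otherwise take $x\in T(p)$ of least height above $\alpha$. Then $\operatorname{ht}\operatorname{pr}_p(x)<\alpha$. If $x$ is a step, let $q=p$; all nodes of that height are then steps.

If $x=\langle1,A,f\rangle$, choose $v$ with $\operatorname{ht}f(v)>\alpha$. By (J), choose $u\le p_A$ with $f(u)=f(p_A)\oplus f(v)$. Put $q=p\wedge_Au$. Then $\operatorname{pr}_q(x)=f(u)$ consists of one step, which jumps over $\alpha$. The other nodes of the same height as $x$ are copies of $x$, so by (2.2) each has a single predecessor as well. ∎

## 4. The forcing with finite conditions

From now on $\lambda$ and $\theta$ are as in the Main Theorem, and $\mathbb P$ is the poset of the universe $(H(\theta),\lambda)$. Let $\mathcal E$ be the set of all $M\prec H(\theta)$ with $\lambda\in M$ that are $\mu$-models for some regular $\mu<\lambda$.

Let $M\in\mathcal E$ have size $\mu$, and let $\pi:A\to M$ be the inverse of its transitive collapse. Put $\lambda^A=\pi^{-1}(\lambda)$. Since $\mu+1\subseteq M$, the universe $A$ is a coordinate of level $\mu$, and $\pi$ is the identity on $H(\mu^+)^A$.

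By elementarity and uniform definability, $\pi$ maps $\mathbb P^A$ isomorphically onto $\mathbb P\cap M$ and commutes with $\oplus$. The restriction of any $u\in\mathbb P^A$ to addresses of level $\le\mu$ lies in $H(\mu^+)^A$, so $\pi$ fixes it. Hence Lemma 3.4 applies, and we define

$$m_M=m^{H(\theta)}(A,\pi{\restriction}\mathbb P^A).$$

Note that $(m_M)_A$ is the empty condition.

For every extent $a$ with $a\cap\lambda>0$, the array with empty base and top $\{\langle0,a,\emptyset\rangle\}$ is in $\mathbb P$. It follows that $\operatorname{top}(m_M)$ consists of one pointer $x_M$, and

$$\operatorname{ht}x_M=\sup(M\cap\lambda),\qquad e(x_M)=\bigcup\big(M\cap[\lambda^+]^{<\lambda}\big).\tag{4.1}$$

**Lemma 4.1.** *Let $M,A,\pi$ be as above. Let $q\le m_M$ and $w\in\mathbb P\cap M$.*

- (a) *$q\le w$ if and only if $q_A\le\pi^{-1}(w)$.*
- (b) *If $w\le\pi(q_A)$, then $q\wedge_A\pi^{-1}(w)$ is the greatest lower bound of $q$ and $w$.*

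*Proof.* (a) If $q_A\le\pi^{-1}(w)$, then $q\le\pi(q_A)\le w$ by Lemma 3.4. Otherwise Lemma 3.5 gives $u\le q_A$ incompatible with $\pi^{-1}(w)$. By elementarity, $\pi(u)$ is incompatible with $w$. By Lemma 3.4, $q\wedge_Au$ is below both $q$ and $\pi(u)$. So $q\not\le w$.

(b) For $r\le q$, part (a) shows that $r\le w$ if and only if $r_A\le\pi^{-1}(w)$. Now apply Corollary 3.2. ∎

Fix a function $g$ that assigns to each pair $(p,\alpha)$ as in Lemma 3.6 a condition $g(p,\alpha)$ as in its conclusion.

**Definition.** We define increasing sets $X_n$ of *items*, each item having a *value* in $\mathbb P$, and increasing sets $\mathbb M_n$.

- $X_0=\mathcal E$. The value of $M\in\mathcal E$ is $m_M$.
- $\mathbb M_n$ is the set of finite $F\subseteq X_n$ whose values have a greatest lower bound in $\mathbb P$. We denote this bound by $p_F$.
- $X_{n+1}$ consists of the members of $\mathcal E$ and the pairs $(F,\alpha)$ with $F\in\mathbb M_n$, $0<\alpha<\lambda$ and $\alpha\notin C(p_F)$. The value of $(F,\alpha)$ is $g(p_F,\alpha)$.

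Let $\mathbb M=\bigcup_{n<\omega}\mathbb M_n$, ordered by reverse inclusion. Its defining parameters are $\lambda$, $\theta$ and $g$.

The item $(F,\alpha)$ is a promise, made in the presence of $F$, to keep $\alpha$ out of the generic club. Promises play the role of the decorations in [N1] and [G]. Each condition is built from finitely many models and ordinals.

The following facts are immediate from the definition.

- (M1) If $F\subseteq E$ are conditions, then $p_E\le p_F$.
- (M2) If $p_E$ and $p_F$ have a greatest lower bound, then $E\cup F$ is a condition and $p_{E\cup F}$ is that bound.
- (M3) If $p_E\le p_F$, then $E\Vdash F\in\dot G$. Indeed, by (M1) and (M2), $E'\cup F$ is a condition for every condition $E'\supseteq E$.
- (M4) If $(F,\alpha)$ is an item, then $E=F\cup\{(F,\alpha)\}$ is a condition, and $p_E=g(p_F,\alpha)$.

Suppose $M\in\mathcal E$ and $p_F\in M$. Lemma 4.1(b), applied with $q=m_M$ and $w=p_F$, together with (M2), gives

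$$F\cup\{M\}\in\mathbb M,\qquad \operatorname{top}(p_{F\cup\{M\}})=\{x_M\}.\tag{4.2}$$

**Proof of (1).** Let $M=M^*\cap H(\theta)$ be as in the statement. Then $M\in\mathcal E$. Both $\mathbb M$ and the map $F\mapsto p_F$ belong to $M^*$. If $F\in\mathbb M\cap M$, then $p_F\in M$, so (4.2) applies.

Now let $M\in F\in\mathbb M$. Then $p_F\le m_M$. Put $w=\pi((p_F)_A)\in M$. By Lemma 3.4, $p_F\le w$. By elementarity of $M^*$, there is $F'\in\mathbb M\cap M$ with $p_{F'}\le w$.

Suppose $F'\subseteq E\in\mathbb M\cap M$. Then $p_E\in M$ and $p_E\le w$. By Lemma 4.1(b) and (M2), $F\cup E\in\mathbb M$.

Every dense subset of $\mathbb M\cap M$ contains such an $E$, and the argument applies to every extension of $F$. So every condition containing $M$ is strongly $M$-generic. ∎

## 5. Preservation

In this section we prove (2). The hypothesis gives $\mu^{<\mu}=\mu$ for every regular $\mu\le\lambda$. In particular $|H(\lambda)|=\lambda$, and for regular $\mu<\lambda$ every element of $H(\chi)$ belongs to a $\mu$-model $M^*\prec H(\chi)$.

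**The Knaster property.** Let $F_\xi\in\mathbb M$ for $\xi<\lambda^+$. By (4.1) and (4.2), we may extend each $F_\xi$ so that $\operatorname{top}(p_{F_\xi})=\{x_\xi\}$ with $\xi\in e(x_\xi)$.

Pass to $\lambda^+$ indices for which the base $b=p_{F_\xi}^-$, the collapse $\bar x_\xi$ and the height of $x_\xi$ are constant. By the $\Delta$-system lemma, we may assume that the extents form a $\Delta$-system with root $a$.

For $\xi>\sup a$, the sets $e(x_\xi)\setminus a$ are nonempty and pairwise disjoint. At most $\lambda$ of them meet any given ordinal below $\lambda^+$. So we can thin out again to arrange

$$a<e(x_\xi)\setminus a<e(x_\eta)\setminus a\qquad\text{for }\xi<\eta.$$

Now $x_\xi$ and $x_\eta$ are twins. The row $\{x_\xi,x_\eta\}$ is stable below $b$, since both singletons are. The array $r$ with base $b$ and this top row satisfies $T(r)=T(p_{F_\xi})\cup T(p_{F_\eta})$. So $r$ is the greatest lower bound of $p_{F_\xi}$ and $p_{F_\eta}$. By (M2), $F_\xi\cup F_\eta\in\mathbb M$.

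For the rest of the paper, let $G\subseteq\mathbb M$ be generic over $V$.

**Lemma 5.1.** *In $V$, let $\mu<\lambda$ be regular and let $\rho\ge2$ be a cardinal. The range of every function $\mu\to\rho$ in $V[G]$ is covered by a set of size at most $\mu$ in $V$. In $V[G]$ there are at most $(\rho^\mu)^V$ such functions.*

*Proof.* Let $\tau$ be a name for such a function. By (1) and density, there are a $\mu$-model $M^*$ as in (1) with $\tau\in M^*$, and a condition $F_0\in G$ containing $M=M^*\cap H(\theta)$. Let $\pi:A\to M$ be as before. In $V$, put

$$Z=\{(i,\beta,\pi^{-1}(p_F)):i<\mu,\ F\in\mathbb M\cap M,\ F\Vdash\tau(i)=\beta\}.$$

This is a subset of $\mu\times\rho\times A$ of size at most $\mu$. We claim that

$$\tau^G(i)=\beta\iff\exists u\,\exists E\in G\ \big((i,\beta,u)\in Z\text{ and }(p_E)_A\le u\big).$$

Suppose $\tau^G(i)=\beta$. By elementarity and strong genericity, some $F\in G\cap M$ forces this. Take $E\in G$ including $F\cup F_0$. Then $p_E\le m_M$ and $p_E\le p_F$. So $(p_E)_A\le\pi^{-1}(p_F)$ by Lemma 4.1(a).

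Conversely, suppose the right side holds, with $F$ witnessing $(i,\beta,u)\in Z$. We may assume $E\supseteq F_0$. Lemma 4.1(a) gives $p_E\le p_F$. So $F\in G$ by (M3), and $\tau^G(i)=\beta$.

Thus the range of $\tau^G$ is covered by a projection of $Z$, and $\tau^G$ is determined by $G$ and the pair $(A,Z)$. Since $A\in H(\mu^+)$, there are at most $\rho^\mu$ such pairs in $V$. ∎

**Cofinalities.** Suppose $\rho\le\lambda$ is regular in $V$ and has cofinality $\mu<\rho$ in $V[G]$. Then $\mu$ is regular in $V$, and this contradicts the covering in Lemma 5.1. Regular cardinals above $\lambda$ remain regular by the chain condition. So all cofinalities and cardinals are preserved.

**The continuum function.** For regular $\nu<\lambda$, Lemma 5.1 gives $2^\nu=\nu^+$ in $V[G]$. Hence every singular $\nu<\lambda$ is a strong limit in $V[G]$. There $2^\nu=\nu^{\operatorname{cf}\nu}=\nu^+$, again by Lemma 5.1.

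Now let $\nu\ge\lambda$. There are at most $\lambda$ bases, and at most $\lambda\cdot(\lambda^+)^{<\lambda}=\lambda^+$ nodes. So $|\mathbb P|\le\lambda^+$. By (M3), conditions $E,F$ with $p_E=p_F$ are equivalent. Counting nice names, and using the $\lambda^+$-chain condition, we get

$$(2^\nu)^{V[G]}\le\big((\lambda^+)^{\lambda\cdot\nu}\big)^V=(2^\nu)^V.$$

This proves (2). ∎

## 6. The generic objects

Put

$$\mathcal T=\bigcup_{F\in G}T(p_F),\qquad C=\{\operatorname{ht}x:x\in\mathcal T\},\qquad \mathcal F=\{e(x):x\in\mathcal T\}.$$

Any finitely many nodes of $\mathcal T$ lie in a single $T(p_F)$ with $F\in G$, so Lemma 2.2 applies to them. By (4.1), (4.2) and density,

$$\text{every }a\in[\lambda^+]^{<\lambda}\cap V\text{ is contained in a member of }\mathcal F.\tag{6.1}$$

### The club

**Proof of (3).** By (6.1), $C$ is unbounded in $\lambda$. Also $0\notin C$.

Let $F\in\mathbb M$ and $0<\alpha<\lambda$. If $\alpha\in C(p_F)$, then $F$ forces $\alpha\in C$. Otherwise let $E=F\cup\{(F,\alpha)\}$. By (M4), $T(p_E)$ contains a step $\langle0,a,R\rangle$ that jumps over $\alpha$. The predecessors of a step do not depend on the condition. So by Lemma 2.2(c), $E$ forces

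$$C\cap(\operatorname{ht}R,\alpha]=\emptyset.$$

By density, $C$ is closed. Moreover, the ordinals that $F$ forces into $C$ are exactly those in the finite set $C(p_F)$. So no condition forces an infinite ground model set to be a subset of $C$. ∎

**Corollary 6.1.** *In $V[G]$, every regular uncountable $\nu\le\lambda$ has a club subset with no infinite subset in $V$.*

*Proof.* For $\nu<\lambda$, take a limit point $\delta$ of $C$ of cofinality $\nu$. Take a continuous increasing cofinal map $\nu\to\delta$ in $V$. The preimage of $C$ under this map is as required. ∎

### The morass

For $a\in\mathcal F$, write $\mathcal F{\restriction}a=\{a'\in\mathcal F:a'\subsetneq a\}$. We use Velleman's definition [V], in the form given in [G, Definition 5.1] for $\lambda=\omega_2$. A family $\mathcal F\subseteq[\lambda^+]^{<\lambda}$ is a *simplified $(\lambda,1)$-morass* if the following hold.

- (i) It is well-founded and directed under inclusion, and $\bigcup\mathcal F=\lambda^+$.
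- (ii) $|\mathcal F{\restriction}a|<\lambda$ for all $a\in\mathcal F$.
- (iii) If $a,a'\in\mathcal F$ have the same rank in $(\mathcal F,\subsetneq)$, then they have the same order type, and the order isomorphism carries $\mathcal F{\restriction}a$ onto $\mathcal F{\restriction}a'$.
- (iv) For each $a\in\mathcal F$, either $\mathcal F{\restriction}a$ is directed, or
$$\mathcal F{\restriction}a=\{a_0,a_1\}\cup\mathcal F{\restriction}a_0\cup\mathcal F{\restriction}a_1$$
for some $a_0,a_1$ of the same rank with $a_0\cap a_1<a_0\setminus a_1<a_1\setminus a_0$ and both differences nonempty.

**Proof of (4).** Let $x,y\in T(p_F)$ with $F\in G$. By Lemma 2.2(d),

$$e(y)\subsetneq e(x)\iff y\in p_F[x]\setminus\{x\}.\tag{6.2}$$

In this case $\operatorname{ht}y<\operatorname{ht}x$, so $\mathcal F$ is well-founded. The rest of (i) follows from (6.1), since $\mathcal F\subseteq V$.

Any $y$ as in (6.2) occurs hereditarily in $x$. There are fewer than $\lambda$ such nodes, which gives (ii).

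Suppose $x,x'\in\mathcal T$ have the same height. They are copies, and by (2.2) and (6.2) the shift between them carries $\mathcal F{\restriction}e(x)$ onto $\mathcal F{\restriction}e(x')$. In particular their extents have the same rank. By Lemma 2.2(b), it follows that smaller height gives smaller rank. So equal rank is equivalent to equal height, and (iii) holds.

For (iv), first let $x=\langle0,a,R\rangle\in\mathcal T$ be a step. By (6.2),

$$\mathcal F{\restriction}a=\bigcup_{y\in R}\big(\{e(y)\}\cup\mathcal F{\restriction}e(y)\big).$$

If $|R|\le1$, this family is empty or has a largest element, so it is directed. If $R$ is a pair of twins, the second alternative of (iv) holds.

Now let $x\in\mathcal T$ be a pointer, and let $y_0,y_1\in\mathcal T$ have extents properly contained in $e(x)$. Take $F\in G$ with $x,y_0,y_1\in T(p_F)$. Given any condition $E\supseteq F$, put

$$\alpha=\operatorname{ht}\operatorname{pr}_{p_E}(x)+1.$$

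Since $\operatorname{ht}x$ is a limit, $\alpha<\operatorname{ht}x$. By Lemma 2.2(c), $\alpha\notin C(p_E)$, and $\operatorname{ht}x$ is the least member of $C(p_E)$ above $\alpha$. By (M4) and Lemma 3.6, $x$ has a single predecessor in $p_{E\cup\{(E,\alpha)\}}$.

By density, there is $E'\in G$ with $E'\supseteq F$ and $\operatorname{pr}_{p_{E'}}(x)=\{z\}$ for some $z$. By (6.2), $y_0,y_1\in p_{E'}[z]$. Hence

$$e(y_0)\cup e(y_1)\subseteq e(z)\subsetneq e(x).$$

So $\mathcal F{\restriction}e(x)$ is directed. ∎

### The tree and the bounding function

**Proof of (5).** For $\gamma<\lambda$, let $\gamma^*=\min(C\setminus\gamma)$. Let $\varphi(\gamma)<\lambda$ be the common order type of the extents of the nodes in $\mathcal T$ of height $\gamma^*$.

For $\alpha<\lambda^+$, define $k_\alpha:\lambda\to\lambda$ as follows. If some $x\in\mathcal T$ of height $\gamma$ has $\alpha\in e(x)$, put $k_\alpha(\gamma)=\operatorname{ot}(e(x)\cap\alpha)+1$. Otherwise put $k_\alpha(\gamma)=0$. This is well defined by Lemma 2.2(a). By (6.1), the functions $k_\alpha$ are pairwise distinct.

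We claim that for $\gamma\in C$, the value $k_\alpha(\gamma)$ determines $k_\alpha{\restriction}\gamma$. If the value is $0$, then $k_\alpha{\restriction}\gamma$ is constantly $0$ by Lemma 2.2(b).

Otherwise fix $x\in\mathcal T$ of height $\gamma$ with $\alpha\in e(x)$. Suppose $y\in\mathcal T$ has smaller height and $\alpha\in e(y)$. Then $e(y)\subseteq e(x')$ for some $x'\in\mathcal T$ of height $\gamma$. The shift from $x'$ to $x$ is the identity up to and including $\alpha$. So it takes $y$ to a node of $\mathcal T$ with extent inside $e(x)$ that gives the same value of $k_\alpha$. Thus $k_\alpha{\restriction}\gamma$ can be computed from $\mathcal F{\restriction}e(x)$ and $\alpha$. By (2.2) and (6.2), the result depends only on the position of $\alpha$ in $e(x)$. This proves the claim.

Since $k_\alpha(\gamma)\le\varphi(\gamma)$ and $C$ is unbounded, the tree

$$\{k_\alpha{\restriction}\gamma:\alpha<\lambda^+,\ \gamma<\lambda\}$$

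has levels of size $<\lambda$. The functions $k_\alpha$ give $\lambda^+$ cofinal branches.

Finally, let $0<\alpha<\lambda^+$ and let $\sigma:\lambda\to\alpha$ be onto. The associated canonical function is $\gamma\mapsto\operatorname{ot}\sigma[\gamma]$. For $i<\lambda$, use (6.1) to choose a node of $\mathcal T$ whose extent contains $\alpha$ and $\sigma(i)$, and let $j(i)$ be its height.

Suppose $\gamma>0$ is closed under $j$. By Lemma 2.2(b), for each $i<\gamma$ some node of height $\gamma^*$ has both $\alpha$ and $\sigma(i)$ in its extent. By Lemma 2.2(a), all these extents agree below $\alpha$. So any one of them includes $\sigma[\gamma]\cup\{\alpha\}$. Hence $\operatorname{ot}\sigma[\gamma]<\varphi(\gamma)$ for club many $\gamma$. ∎

The proofs of (1), (2) and (5) form new conditions only by adding models and taking unions. They therefore apply unchanged to $\mathbb M_0$. This completes the proof of the Main Theorem.
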